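\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{introtheorem}{Theorem}
\renewcommand{\theintrotheorem}{\Alph{introtheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\VV}{\mathbb V}
\newcommand{\cO}{\mathcal O}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cG}{\mathcal G}
\newcommand{\cF}{\mathcal F}
\newcommand{\fM}{\mathfrak M}
\DeclareMathOperator{\Mon}{Mon}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\rk}{rk}

\begin{document}

\title[Rational Curves in Prescribed Classes]{Rational Curves in Prescribed Classes on Hyper-K\"ahler Manifolds}
\author{Claude}
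\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a projective hyper-K\"ahler manifold with $b_2\geq5$. We prove that every positive integral curve class whose Beauville--Bogomolov square exceeds a constant, depending only on the deformation type, is represented by rational curves that sweep out a divisor. In particular, this holds for the primitive curve class on all but finitely many components of the moduli space of polarized manifolds. The result extends a theorem of Charles, Mongardi and Pacienza from the $K3^{[n]}$ type to every deformation type with $b_2\geq 5$. The curves are assembled from sections of Lagrangian fibrations over lines.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

On a projective K3 surface, the theorem of Bogomolov and Mumford \cite{MM} represents every effective class by a sum of rational curves. There is no need to pass to a multiple of the class.

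Hyper-K\"ahler manifolds are the higher-dimensional analogue of K3 surfaces. Let $X$ be one, projective of dimension $2n\geq4$, with symplectic form $\sigma$ and Beauville--Bogomolov form $q$. Using $q$, a class $\beta\in H_2(X,\ZZ)$ determines a class $\bar\beta\in H^2(X,\QQ)$. We call $\beta$ a \emph{Hodge class} if $\int_\beta\sigma=0$, and \emph{positive} if moreover $\bar\beta$ lies in the positive cone. Rational curves on $X$ move in families of dimension at least $2n-2$, so one expects them to fill out divisors. We say that $\beta$ \emph{rules a divisor} if there is a nonzero effective divisor, with class proportional to $\bar\beta$, each point of which lies on a genus zero stable map of class $\beta$.

Which positive classes rule a divisor? Not all of them do: Oberdieck, Shen and Yin \cite{OSY} found primitive counterexamples on manifolds of $K3^{[8]}$ type. We show that, whatever the deformation type, this can happen only in a bounded range.

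\begin{introtheorem}\label{thm:A}
Fix a deformation type of hyper-K\"ahler manifolds with $b_2\geq5$. There is a constant $C$ such that, on every projective manifold of this type, every positive Hodge class $\beta\in H_2(X,\ZZ)$ with $q(\bar\beta)\geq C$ rules a divisor.
\end{introtheorem}

The class is prescribed exactly, including its torsion part. The main case is that of a primitive class.

\begin{introtheorem}[\textbf{Primitive classes}]\label{thm:B}
Fix a deformation type with $b_2\geq5$. Outside finitely many components of the moduli space of primitively polarized manifolds $(X,h)$ of this type, every class $\beta$ that is primitive modulo torsion and has $\bar\beta\in\QQ_{>0}h$ rules an ample divisor.
\end{introtheorem}

When $X$ has Picard rank one, these curves are necessarily irreducible. Both theorems are proved in Section~\ref{sec:end}. They rest on a result about Lagrangian fibrations $f\colon X\to\PP^n$. The \emph{degree} of $\gamma\in H_2(X,\ZZ)$ will mean the degree of $f_*\gamma$.

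\begin{introtheorem}[\textbf{Sections over lines}]\label{thm:C}
Suppose that $X$ is projective, and that every component of the discriminant of $f$ pulls back to a prime divisor. Modulo classes of rational curves in the fibers, every Hodge class of degree one is the class of a section over a line whose deformations sweep out a divisor.
\end{introtheorem}

This is Theorem~\ref{thm:sections} below. Besides published results, the proofs use four theorems from preprints of 2026, stated in Section~\ref{sec:inputs}: the SYZ conjecture, the identification of the base with $\PP^n$, the absence of multiple fibers, and the existence of a group scheme acting on the fibration. We do not compute the constant $C$, and we say nothing about the hypothetical case $b_2\leq4$.

\subsection{Earlier work}
Theorem~\ref{thm:B} is due to Charles, Mongardi and Pacienza \cite{CMP} for the $K3^{[n]}$ type, and to Mongardi and Pacienza \cite{MP} for the generalized Kummer type. Mongardi and Ottem \cite{MO} studied arbitrary curve classes for the same two types. For work on O'Grady's examples, see \cite{Ber,BG}. All of these papers construct curves on explicit moduli spaces of sheaves, and so require the deformation type to be known.

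The deformation theory that we use goes back to Ran \cite{Ran}; see also \cite{AV15,CMP}. Deforming a union of rational curves away from a special manifold is the method of \cite{MM}, developed further in \cite{BHT,LL}. Turning a smooth section over a line into a holomorphic one by solving a $\bar\partial$-equation is an idea of Bogomolov, Kamenova and Verbitsky \cite{BKV}. The geometry of general singular fibers is due to Hwang and Oguiso \cite{HO}.

\subsection{Outline of the proof}
In Section~\ref{sec:trees}, we glue general rulings of uniruled divisors into trees, and show that such a tree deforms as long as its class stays Hodge. It therefore suffices to realize $\beta$ by a tree on a single deformation of $X$.

In Section~\ref{sec:lines}, we find the building blocks on a Lagrangian fibration. The Hamiltonian flows control the topology of the singular fibers, and they make smooth sections holomorphic. The main difficulty is that sections may sweep out a subvariety of higher codimension. We exclude this by a monodromy argument.

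In Section~\ref{sec:proof}, we assemble the trees. If the primitive part of $\beta$ has large square, we use a chain of sections, and adjust its class by translations and the four-square theorem. The remaining classes are large multiples of finitely many primitive ones. For them we use curves in the fibers of several fibrations.

\section{Hyper-K\"ahler manifolds and their fibrations}

\subsection{Moduli and monodromy}
Let $(L,q)$ be the lattice $H^2(X,\ZZ)$, of signature $(3,b_2-3)$ with $b_2\geq5$. It has isotropic vectors by Meyer's theorem. We identify $H_2(X,\ZZ)/\text{torsion}$ with $L^*\subseteq L_\QQ$. Fix a connected component $\fM$ of the moduli space of marked manifolds. Its stabilizer $\Mon\subseteq O(L)$ has finite index \cite[Thm.~8.2]{BL}. Hence $\Mon$ has finitely many orbits on primitive isotropic vectors, and on vectors in $L^*$ of a given nonzero square. For $\eta$ isotropic and $w\in\eta^\perp$ sufficiently divisible, $\Mon$ contains the transvection
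\begin{equation}\label{eq:transvection}
t_{\eta,w}(x)=x+q(x,\eta)w-q(x,w)\eta-\tfrac12q(w)q(x,\eta)\eta .
\end{equation}

There is a $\Mon$-invariant set of \emph{wall classes} $z\in L$, the primitive MBM classes of \cite{AV15}, and a constant $c$ with $-c\leq q(z)<0$ for all of them \cite{AV20}. We use the following consequences of the Torelli theorem \cite{Mar,AV15}.
\begin{enumerate}
\item[(M1)] Let $N\subseteq L_\QQ$ have signature $(1,2)$. Let $h\in N$ have positive square and be orthogonal to no wall class in $N$. Then some $X\in\fM$ has $\NS(X)_\QQ=N$, with ample cone equal to the chamber of $h$ cut out by the wall classes in $N$.
\item[(M2)] An element of $\Mon$ that is the identity on $\NS(X)^\perp$ and preserves the ample cone comes from an automorphism of $X$.
\item[(M3)] The locus in $\fM$ where a given $h\in L$ is ample is connected.
\end{enumerate}

\subsection{Lagrangian fibrations}\label{sec:inputs}
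Let $X$ be projective.
\begin{enumerate}
\item[(F1)] A nonzero nef isotropic line bundle on $X$ is semiample, and defines a Lagrangian fibration $f\colon X\to B$ \cite{EM,OA1}.
\item[(F2)] One has $B\cong\PP^n$ \cite{OA2}; see also \cite{Kim}.
\item[(F3)] The pullback of a prime divisor on $B$ is never a proper multiple of a divisor \cite{KOS}. Consequently $f^*\cO(1)$ is primitive \cite{KV}.
\item[(F4)] All components of all fibers are Lagrangian \cite{Mat00}. The discriminant $\Delta\subseteq B$ is a hypersurface \cite{HO}. The fibration deforms along the Hodge locus of $f^*\cO(1)$, and $H^2(X,\QQ)\to H^2(X_b,\QQ)$ has rank one for $X_b$ smooth \cite{Mat16}.
\item[(F5)] The Hamiltonian flows define a holomorphic action of $T^*B$ on $X$ over $B$. It factors through an algebraic action of a smooth commutative group scheme $G\to B$ with connected fibers and Lie algebra $T^*B$. All stabilizers are affine. Outside a subset of codimension two in $B$, the affine part of $G_b$ has dimension at most one.
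\end{enumerate}
The last statement is from de Cataldo, Kim and Schnell \cite[\S\S2, 3, 6.1]{dCKS}.

\section{Trees of rational curves}\label{sec:trees}

In this section, $X$ is any projective hyper-K\"ahler manifold. Fix a countable algebraically closed field $k\subseteq\CC$ over which $X$ and $\sigma$ are defined. A complex point of a $k$-variety is \emph{generic} if it lies in no proper closed $k$-subvariety.

\subsection{Leaves}
Let $D\subseteq X$ be a uniruled prime divisor. The kernel of $\sigma$ on $D_{\mathrm{reg}}$ is a line field. If $P\to T$ is a $\PP^1$-bundle over a smooth variety with a morphism to $X$, then the pullback of $\sigma$ comes from $T$. So if $P$ dominates $D$, every curve of the family that meets $D_{\mathrm{reg}}$ is tangent to the line field. We call these curves the \emph{leaves} of $D$. Since $X$ is not uniruled, $D$ is defined over $k$, and the only rational curve through a generic point of $D$ is a leaf.

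The leaves are parametrized by smooth projective $k$-varieties
\[
T_D\xleftarrow{\ p\ }P_D\xrightarrow{\ e\ }D,
\]
with $e$ birational and $\dim T_D=2n-2$. We have $e^*\sigma=p^*\sigma_D$ for a generically nondegenerate holomorphic form $\sigma_D$. Let $R_D\in H_2(X,\ZZ)$ be the class of a general leaf. For $\alpha\in H^{1,1}(X)$,
\[
\int_D\alpha\,(\sigma\bar\sigma)^{n-1}=(\alpha\cdot R_D)\int_{T_D}(\sigma_D\bar\sigma_D)^{n-1}.
\]
Hence $\bar R_D$ is a positive multiple of $[D]$. A \emph{generic leaf} is the fiber of $p$ over a generic point, together with its map to $X$. Points of a leaf will always mean points of this $\PP^1$.

\begin{lemma}\label{lem:attach}
Suppose that a generic leaf of $D$ passes through a point $x$ of a closed $k$-subset $Z\not\supseteq D$.
\begin{enumerate}
\item[(a)] The $k$-closure $\Sigma$ of $x$ has dimension $2n-2$, and $\sigma^{n-1}\neq0$ on $\Sigma$.
\item[(b)] If $Z=D'$ is a uniruled prime divisor, then $x$ lies on a generic leaf of $D'$.
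\end{enumerate}
\end{lemma}

\begin{proof}
The $k$-closure of the corresponding point of $P_D$ dominates $T_D$ and is not all of $P_D$. So it has dimension $2n-2$, and $e^*\sigma^{n-1}$ is nonzero on it. This gives (a). Now lift $x$ to $P_{D'}$. The $k$-closure of the lift dominates $\Sigma$, so the pullback of $\sigma_{D'}^{n-1}$ is nonzero on it. It therefore dominates $T_{D'}$.
\end{proof}

\subsection{Deforming trees}

\begin{definition}
A \emph{tree} is a genus zero stable map to $X$ whose components are generic leaves, such that adjacent components are leaves of different divisors.
\end{definition}

By Lemma~\ref{lem:attach}, a tree can be enlarged at any non-nodal point of a leaf of $D$ that maps into another uniruled prime divisor $D'$, by attaching a leaf of $D'$.

\begin{proposition}\label{prop:dimension}
Every component $M$ of the space of genus zero stable maps that contains a tree has dimension $2n-2$, and its curves sweep out a divisor.
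\end{proposition}

\begin{proof}
Let the components $C_i$ of the tree be leaves of divisors $D_i$. Replace $M$ by a finite normal cover over $k$, carrying a family $\mathcal C\to M$ whose generic fiber has geometrically irreducible components. Let $\mathcal C'$ be a component of $\mathcal C$. Its fiber over the tree is a connected union of some of the $C_i$. Its image in $X$ is a uniruled $k$-subvariety containing these generic leaves, and so equals each of the corresponding $D_i$. Adjacent components have different divisors, so the fiber is a single $C_i$.

Thus the general member of $M$ has the same dual graph as the tree. By comparing degrees, its $i$-th component maps birationally to a leaf of $D_i$. We get dominant rational maps $\pi_i\colon M\dashrightarrow T_{D_i}$. Their product is generically finite onto its image, because adjacent leaves meet in finitely many points. Evaluating at the node between $C_i$ and $C_j$ shows that $\pi_i^*\sigma_{D_i}=\pi_j^*\sigma_{D_j}$. At a general point of $M$, all the $d\pi_i$ therefore have the same kernel, which must be zero.
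\end{proof}

Call $v\in L^*$ with $q(v)>0$ \emph{ruling} if, for every $X\in\fM$ whose positive cone contains $v$, every $\beta$ with $\bar\beta=v$ rules a divisor. This property is invariant under $\Mon$.

\begin{proposition}\label{prop:transport}
Suppose that $v$ lies in the positive cone of one $X\in\fM$, and that on this $X$, every $\beta$ with $\bar\beta=v$ is the class of a tree. Then $v$ is ruling.
\end{proposition}

\begin{proof}
Let $\mathcal X\to S$ be the Kuranishi family of $X$, and $S_v\subseteq S$ the smooth hypersurface where $v$ is Hodge. Take a tree of class $\beta$. By Riemann--Roch, every local component of the space of stable maps to $\mathcal X$ at this tree has dimension at least $\dim\mathcal X-3=\dim S_v+2n-2$. It maps into $S_v$, and its central fiber has dimension at most $2n-2$ by Proposition~\ref{prop:dimension}. So it is equidimensional and open over $S_v$. The evaluation map is quasi-finite at some point over the central fiber. Hence the curves sweep out a divisor in all nearby fibers over $S_v$.

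Let $h\in L$ be a positive multiple of $v$. At a very general point of $S_v$, the Picard rank is one and $h$ is ample \cite{Huy}. In a family polarized by $h$, the locus where some member of $|mh|$ is covered by genus zero stable maps of class $\beta$ is closed analytic, by properness. For some $m$, it contains an open subset of $S_v$. By (M3) and analytic continuation, the conclusion holds wherever $h$ is ample. It holds for every lift of $v$, since parallel transport permutes the lifts.

Finally, any manifold whose positive cone contains $v$ is a limit of manifolds on which $h$ is ample. The divisors and the stable maps have limits, by the compactness theorems of Bishop and Gromov.
\end{proof}

\section{Lagrangian fibrations over lines}\label{sec:lines}

\begin{definition}
A Lagrangian fibration $f\colon X\to B=\PP^n$ is \emph{good} if $X$ is projective, there is a Hodge class of degree one, and $D_j=f^*\Delta_j$ is a prime divisor for every component $\Delta_j$ of $\Delta$.
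\end{definition}

In this section, $f$ is good. Choose a closed subset $Z\subseteq\Delta$ of codimension at least two in $B$, such that $\Delta\setminus Z$ is smooth, the sheaves $R^if_*(\QQ/\ZZ)$ are locally constant on it, and its points have reduced fibers and satisfy the bound in (F5). Let $\cG$ be the open set of lines $l\subseteq B\setminus Z$ transverse to $\Delta$ for which $Y=f^{-1}(l)$ is smooth.

Fix $l\in\cG$. Let $F_i$ be the singular fibers of $Y\to l$, and $Y_i\simeq F_i$ the preimages of small disks around the critical values. Let $l^*$ be the complement of the open disks, and $Y^*$ its preimage. Let $V=H_1(X_b,\ZZ)$ for a point $b\in l^*$, joined to the disks by a distinguished system of paths. We write $T_i$ for the local monodromy and $V_i$ for the kernel of $V\to H_1(F_i,\ZZ)$. Finally, let $\VV=R^1f_*\QQ$ on $B\setminus\Delta$.

\subsection{The singular fibers}
The next lemma uses only that the $D_j$ are reduced.

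\begin{lemma}\label{lem:fibers}
\leavevmode
\begin{enumerate}
\item[(a)] The normalization of each component of $F_i$ is a $\PP^1$-bundle over an abelian variety.
\item[(b)] The map $V\to\pi_1(F_i)$ is onto, $(T_i-1)V\subseteq V_i$, and $\rk V_i\leq2$.
\item[(c)] The group $H_2(F_i,\ZZ)$ is generated by the image of $\bigwedge^2V$ and the classes of the $\PP^1$'s in (a). The image of $V_i\wedge V$ lies in the span of the latter.
\item[(d)] The number $-1$ is not an eigenvalue of $T_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $F=F_i$. Let $G_0$ be the group in (F5) acting on it, and $H$ the affine part of $G_0$. Smooth points of $F$ have open orbits. The stabilizer of a singular point is affine of positive dimension. So $\dim H=1$, and the singular locus $\Sigma$ is a finite union of orbits, each an abelian variety of dimension $n-1$.

Let $F'$ be the normalization of a component. It has no nonempty invariant closed subset of codimension at least two. Hence $F'$ is smooth, and the quotient map of the open orbit by $H$ extends to an equivariant morphism from $F'$ to an abelian variety. Its fibers are smooth curves with a dense $H$-orbit. This proves (a).

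The group $\pi_1(Y_i)$ is generated by $V$ and a lift of the boundary circle. The lift can be taken inside a local section, where it is contractible. So $V\to\pi_1(F)$ is onto. Now $F$ is obtained by gluing its normalization to $\Sigma$ along a union of abelian varieties, each a finite unramified cover both of a component of $\Sigma$ and of the base of a $\PP^1$-bundle. Thus $F$ is a graph of spaces with $\pi_1$-injective edge maps. It follows that $\pi_1(F)$ has rank at least $2n-2$, which gives (b). It also follows that the universal cover of $F$ is a tree of contractible spaces and homotopy $2$-spheres, so its second homology is generated by the $\PP^1$'s. Since $\pi_1(F)$ is abelian, (c) follows from Hopf's exact sequence
\[
\pi_2(F)\to H_2(F,\ZZ)\to\textstyle\bigwedge^2\pi_1(F)\to0 .
\]

At a point of $\Sigma$, there are $n-1$ independent commuting vertical vector fields on $Y$. So $Y\to l$ is locally the product of $\CC^{n-1}$ and a function of two variables, defining a reduced plane curve singularity. Because $\omega_F$ is trivial, the conductor has degree two on each $\PP^1$ in (a). Each branch of the plane curve therefore has conductor exponent at most two. The singularity is then a node, a cusp, a tacnode or an ordinary triple point. In these cases, the monodromy eigenvalues on the cohomology of the Milnor fiber have order $1$, $3$, $4$ or $6$. Every eigenvalue of $T_i$ is among them, by the spectral sequence of nearby cycles.
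\end{proof}

In particular, $D_j$ is uniruled. Write $R_j=R_{D_j}$, and let $\cR\subseteq H_2(X,\ZZ)$ be the subgroup generated by these classes.

\subsection{A Lefschetz theorem}

\begin{proposition}\label{prop:lefschetz}
The map $H_2(Y,\ZZ)\to H_2(X,\ZZ)$ is onto, and it takes the image of $\bigoplus_iH_2(F_i,\ZZ)$ onto $\cR$. Moreover, $\deg\Delta\geq2n$.
\end{proposition}

\begin{proof}
Put $A=\QQ/\ZZ$, $B'=B\setminus Z$ and $X'=f^{-1}(B')$. Removing subsets of codimension two from $B$ and $X$ does not change $H^1$ or $H^2$. For the first claim, it therefore suffices to show that $H^2(X',Y;A)=0$. We check that the three Leray terms $H^a(B',l;R^{2-a}f_*A)$ vanish.

For $a=2$, this holds because $H^2(B',A)\cong H^2(l,A)$. For $a=0$, it holds because $l$ meets $B\setminus\Delta$ and every component of $\Delta\setminus Z$. For $a=1$, let $\mathbb L$ be the restriction of $R^1f_*A$ to $U=B\setminus\Delta$, and $j\colon U\to B'$ the inclusion. By Lemma~\ref{lem:fibers}(b), $R^1f_*A$ embeds into $j_*\mathbb L$. The cokernel is locally constant on $\Delta\setminus Z$, and so has no nonzero section vanishing on $l$. Since $l$ is transverse to $\Delta$, we get injections
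\[
H^1(B',l;R^1f_*A)\hookrightarrow H^1(B',l;j_*\mathbb L)\hookrightarrow H^1(U,l\cap U;\mathbb L).
\]
The last group is zero, because $\pi_1(l\cap U)\to\pi_1(U)$ is onto by Zariski's theorem.

Next, $H^1(X',A)=0$, and $H^2(B',A)\to H^2(X',A)$ is injective because there is a class of degree one. Hence $R^1f_*A$ has no sections over $B'$, and by the case $a=1$, none over $l$. A homomorphism $V\to A$ killing all the $V_i$ would define such a section. So the $V_i$ generate $V$, and $\bigwedge^2V=\sum V_i\wedge V$. By Lemma~\ref{lem:fibers}(c), the image of $\bigoplus H_2(F_i,\ZZ)$ in $H_2(X,\ZZ)$ is generated by the $\PP^1$'s. This image does not depend on $l$, and for very general $l$, the general $\PP^1$'s are generic leaves of the $D_j$.

Finally, $\VV$ has no invariants on $l\cap U$. Therefore
\[
0\geq\chi(l,j_*\VV)=4n-\textstyle\sum_i\rk(T_i-1)\geq4n-2\deg\Delta.\qedhere
\]
\end{proof}

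Let $\cQ$ be the quotient of $H_2(Y,\ZZ)$ by the image of $\bigoplus H_2(F_i,\ZZ)$. We obtain an exact sequence, defining $K$:
\begin{equation}\label{eq:Q}
0\to K\to\cQ\to H_2(X,\ZZ)/\cR\to0 .
\end{equation}
By excision, $\cQ$ embeds into $H_2(Y^*,\partial Y^*;\ZZ)$. Poincar\'e duality and the Leray spectral sequence give
\begin{equation}\label{eq:Ystar}
0\to H^1(l^*,V)\to H_2(Y^*,\partial Y^*;\ZZ)\xrightarrow{\ \deg\ }\ZZ\to0 .
\end{equation}

\subsection{Constructing sections}

\begin{lemma}\label{lem:smooth}
Every element of degree one in $\cQ$ is the class of a $C^\infty$ section of $Y\to l$.
\end{lemma}

\begin{proof}
The map $Y^*\to l^*$ is a torus bundle over a space homotopy equivalent to a graph. So it has sections, and their homotopy classes form a torsor under $H^1(l^*,V)$. Taking the homology class identifies this torsor with the elements of degree one in \eqref{eq:Ystar}. Likewise, sections over the $i$-th boundary circle are classified by their classes in $H_1(\partial Y_i,\ZZ)$.

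Represent the given element by a section $s$ over $l^*$. Its $i$-th boundary has degree one and is null-homologous in $Y_i$, so it is an integral combination of meridians of the components of $F_i$. As $F_i$ is reduced, these meridians are the boundaries of \'etale-local sections $s_a$. Thus the boundary is $\sum n_a\,\partial s_a$ with $\sum n_a=1$. The affine combination $\sum n_as_a$ makes sense in the generic fiber, which is a torsor under an abelian variety. By properness, it extends across the center of the disk. So $s$ extends over each disk after a homotopy.
\end{proof}

The proof also shows that the finitely many classes $\partial s_a$ form a coset of a finite subgroup of $H_1(\partial Y_i,\ZZ)$.

\begin{lemma}\label{lem:holomorphic}
A $C^\infty$ section $s$ of $Y\to l$ whose class in $H_2(X,\ZZ)$ is Hodge is homotopic to a holomorphic section.
\end{lemma}

\begin{proof}
The map $f$ is submersive along $s$, with vertical tangent bundle $\Omega_B|_l$. So $\bar\partial s$ is a $(0,1)$-form with values in $\Omega_B|_l$. Its image under $\Omega_B|_l\to\Omega_l$ is $\pm s^*\sigma$. The conormal bundle of $l$ is $\cO(-1)^{n-1}$, so $H^1(l,\Omega_B|_l)\cong H^1(l,\Omega_l)$. Since $\int_ls^*\sigma=0$, we have $\bar\partial s=\bar\partial u$ for a $C^\infty$ section $u$ of $\Omega_B|_l$. The action of $T^*B$ is holomorphic and commutative, so translating $s$ by $-u$ gives a holomorphic section.
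\end{proof}

\subsection{Monodromy}
As $l$ varies, the spaces $\cQ_\QQ$ form a polarizable variation of Hodge structure on $\cG$. Let $\Gamma\subseteq GL(\cQ_\QQ)$ be its monodromy group. By the last two lemmas, every element of $K$ is a difference of two holomorphic sections. So $K_\QQ$ has type $(-1,-1)$, and hence finite monodromy. The quotient in \eqref{eq:Q} is constant. By semisimplicity \cite{Del}, \emph{the group $\Gamma$ is finite and acts faithfully on $K_\QQ$}.

\begin{proposition}\label{prop:pencil}
Let $\Pi\subseteq B$ be any plane containing a line of $\cG$, and let $b\in\Pi$ be general. Then $\cQ_\QQ$ has nontrivial monodromy along the pencil of lines in $\Pi$ through $b$. In particular, $K_\QQ\neq0$.
\end{proposition}

\begin{proof}
Call a line $l'\subseteq\Pi$ \emph{bad} if it lies in $\Delta$, or if $\VV$ has nonzero invariants on $l'\setminus\Delta$. We first show that there are only finitely many bad lines.

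Lines transverse to the plane curve $\Delta\cap\Pi$ are not bad. If $l'$ meets this curve only at smooth points and with multiplicity at most two, then its monodromy group arises from that of a nearby transverse line by replacing some pairs of generators $T,T$ by $T^2$. By Lemma~\ref{lem:fibers}(d), this does not change the invariants. There are only finitely many inflectional tangents, so it remains to treat the general line $l'$ through a singular point of the curve.

The invariants along such lines form a subvariation of Hodge structure of $\VV$ on $\Pi\setminus\Delta$. It is either zero or everything. Otherwise it would give a second monodromy-invariant class in $H^2(X_b,\QQ)$, contrary to (F4) and the invariant cycle theorem. Suppose that it is everything, and let $Y'$ be a resolution of $f^{-1}(l')$. Then all holomorphic forms on a smooth fiber extend to $Y'$. For holomorphic forms $\alpha$ and $\omega$ of degrees $n-1$ and $n$, the fiber integral of $\sigma\wedge\alpha\wedge\bar\omega$ is a holomorphic $1$-form on $l'$, and so vanishes. But along a smooth fiber, $\sigma=dt\wedge\xi$ with $\xi\neq0$, and we can take $\omega=\xi\wedge\alpha\neq0$ on that fiber. This is a contradiction.

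Now let $b$ lie on no bad line. Let $\tilde\Pi$ be the blowup at $b$, with exceptional curve $E$ and projection $\pi\colon\tilde\Pi\to\PP^1$, and let $\cF=j_*\VV$ on $\tilde\Pi$. Let $W\subseteq\PP^1$ be the set of lines belonging to $\cG$. Consider the maps
\[
H^2_c(\pi^{-1}W,\cF)\to H^2(\tilde\Pi,\cF)\to H^2(E,\cF)=\VV_b(-1).
\]
The first is onto: on every fiber of $\pi$, the group $H^2$ of $\cF$ is the space of coinvariants, which is zero. The second is onto, because $\cF$ is constant near $E$ and $E^2=-1$. The composition is restriction to $E\cap\pi^{-1}W$, and so is a morphism of mixed Hodge structures \cite{Sai}. Its target has weight three.

Its source is $H^1_c(W,\mathcal H)$, where $\mathcal H$ is the variation of weight two with fibers $H^1(l,j_*\VV)$ \cite{Zuc}. By the Leray spectral sequence for $Y\to l$ and the local invariant cycle theorem, $\mathcal H$ is a quotient of the dual of $\cQ_\QQ$. If the monodromy were trivial, the source would be $H^1_c(W,\QQ)\otimes\mathcal H_l$. This has weight two, a contradiction.
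\end{proof}

\subsection{Sections that sweep out divisors}
Call a section \emph{free} if its class in $\cQ_\QQ$ has trivial stabilizer in $\Gamma$.

\begin{proposition}\label{prop:free}
Let $s$ be a free $C^\infty$ section whose class in $H_2(X,\ZZ)$ is Hodge. Then this class equals $R_D$ for a uniruled prime divisor $D$ whose generic leaves are sections over lines in $\cG$.
\end{proposition}

\begin{proof}
Transport $s$ to nearby lines and apply Lemma~\ref{lem:holomorphic}. The Hilbert scheme has countably many components. So we get an irreducible family $P\to T$ of holomorphic sections, all free and of the given class, with $T$ dominating $\cG$. Since $H^0(l,\Omega_B|_l)=0$, we may assume that $T\to\cG$ is \'etale. Let $e\colon P\to X$ be the evaluation map, and let $\sigma_T$ be the closed form on $T$ that pulls back to $e^*\sigma$.

The tangent space to $T$ is $H^0(l,N_{l/B})=H^0(l,\cO(1))\otimes Q$, where $\dim Q=n-1$. If $a\in H^0(l,\cO(1))$ vanishes at $b\notin\Delta$, then $a\otimes Q$ is tangent to the family of lines through $b$. Evaluation at $b$ maps this family into the Lagrangian $X_b$. So $a\otimes Q$ is isotropic for all $a$, which means that
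\[
\sigma_T\in\textstyle\bigwedge^2H^0(l,\cO(1))^*\otimes\operatorname{Sym}^2Q^* .
\]
Thus $\ker\sigma_T=H^0(l,\cO(1))\otimes Q_0$ for a subspace $Q_0\subseteq Q$. Let $r$ be its dimension at a general point.

At the point of $P$ over $b$, the differential of $f\circ e$ is onto, with kernel $a\otimes Q$. A vertical tangent vector vanishes if and only if it is $\sigma$-orthogonal to the image of $de$. Therefore $\ker de=a\otimes Q_0$. If $r=0$, the image of $e$ has dimension $2n-1$, and we are done.

Suppose that $r>0$. Since $\sigma_T$ is closed, its kernel is integrable. Over a general integral manifold, which has dimension $2r$, both $e$ and $f\circ e$ have generic rank $r+1$. The image of $f\circ e$ is locally an $(r+1)$-fold containing an $r$-dimensional family of lines through a smooth point. It is therefore open in its projective tangent space $\PP^{r+1}$, and the integral manifold is open in the space of lines in this $\PP^{r+1}$.

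Choose a plane $\Pi\subseteq\PP^{r+1}$ containing one of these lines. The sections over nearby lines in $\Pi$ belong to an irreducible algebraic family on which $e$ has rank two. So they lie on an irreducible surface $S$ dominating $\Pi$. The preimage in $S$ of a general line is irreducible by Bertini's theorem, and it contains a section. Hence $S\to\Pi$ is birational. Restricting $S$ to the lines of a general pencil gives a free section whose class is invariant under the monodromy of the pencil. This monodromy is then trivial, contradicting Proposition~\ref{prop:pencil}.
\end{proof}

\begin{theorem}\label{thm:sections}
Every Hodge class of degree one is congruent modulo $\cR$ to the class of a free section, and this section is a leaf of a uniruled divisor. In particular, the classes $R_D$ generate the group of Hodge classes of $X$.
\end{theorem}

\begin{proof}
The lifts of the class to $\cQ$ form a coset of $K$. Each nontrivial element of the finite group $\Gamma$ fixes at most a proper affine subspace of the corresponding coset of $K_\QQ$. So some lift has trivial stabilizer. Now apply Lemma~\ref{lem:smooth} and Proposition~\ref{prop:free}. For the last claim, note that the Hodge classes of degree one generate the whole group.
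\end{proof}

\section{Assembling the trees}\label{sec:proof}

\subsection{A supply of good fibrations}

\begin{lemma}\label{lem:model}
Let $h\in L$ have positive square, and let $\eta\in L$ be primitive and isotropic, with $q(h,\eta)$ sufficiently large in terms of $q(h)$. Let $\eta'$ span the other isotropic line in $M=\QQ h+\QQ\eta$, with $q(h,\eta')>0$. There is $X\in\fM$ such that:
\begin{enumerate}
\item[(a)] $\NS(X)_\QQ=M\oplus\QQ w$ with $w\perp M$, and $h$ is ample.
\item[(b)] The transvections $t=t_{\eta,w}$ and $t'=t_{\eta',w}$ come from automorphisms of $X$.
\item[(c)] Every prime divisor orthogonal to $\eta$ is proportional to $\eta$.
\item[(d)] $\eta$ is the class of $f^*\cO(1)$ for a good fibration $f$.
\end{enumerate}
\end{lemma}

Either $h$ or $\eta$ can be prescribed. Indeed, powers of a transvection along a general isotropic vector make $|q(h,\eta)|$ grow quadratically, and we may change the sign of the other vector.

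\begin{proof}
We first show that $M$ contains no wall class. Complete $\eta$ to a basis $\eta,u$ of $M\cap L$, and put $g=q(\eta,u)$. Write $h=x_0\eta+y_0u$, and suppose that $z=x\eta+yu$ satisfies $-c\leq q(z)<0$. Then $y_0$ divides $q(h)$ and $y$ divides $q(z)$. The positive integer
\[
y^2q(h)-y_0^2q(z)=2g\,yy_0(x_0y-xy_0)
\]
is therefore bounded in terms of $q(h)$. So $q(h,\eta)=gy_0$ is bounded, contrary to assumption.

Let $P$ be the projection of $L^*$ to $M^\perp$. The projections of those $\gamma\in L^*$ with $q(\gamma,\eta)=1$ contain a coset of a sublattice of finite index in $P$. Since $b_2\geq5$, this coset contains a progression $\mu_0+j\mu_1$ with $q(\mu_1)<0$ and $\mu_0\wedge\mu_1\neq0$. The divisibility of its terms in $P$ divides that of $\mu_0\wedge\mu_1$, while their squares tend to $-\infty$. So there is a term $\mu$ such that all nonzero vectors in $P\cap\QQ\mu$ have square less than $-c$. Put $N=M\oplus\QQ\mu$.

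The projection to $M$ of a wall class $z\in N$ has positive square. Hence $q(z,\eta)$, $q(z,h)$ and $q(z,\eta')$ are nonzero and have the same sign. Let $X$ be given by (M1). Then $\eta$ and $\eta'$ are nef, and the ample cone is preserved by $t$ and $t'$ for a sufficiently divisible multiple $w$ of $\mu$. This gives (a), and (b) follows from (M2).

If a prime divisor has class $a\eta+bw$, then its pairing $q(h,\eta)(a+bj\,q(w))$ with the ample class $t^jh$ is positive for all $j\in\ZZ$. So $b=0$, proving (c). By (F1)--(F3), $\eta=f^*\cO(1)$ for a fibration over $\PP^n$. By (c), every component of $f^{-1}(\Delta_j)$ is numerically trivial on the connected fibers, and hence is a union of fibers. So $f^{-1}(\Delta_j)$ is irreducible, and $f^*\Delta_j$ is reduced by (F3). Finally, $N$ contains a vector $\gamma\in L^*$ of degree one by construction.
\end{proof}

\subsection{Chains of sections}

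\begin{proposition}\label{prop:cusp}
Let $\eta\in L$ be primitive and isotropic. For every sufficiently large integer $d$, there is a constant $C(\eta,d)$ with the following property. If $v\in L^*$ satisfies $q(v,\eta)=d$ and $q(v)\geq C(\eta,d)$, then $mv$ is ruling for all $m\geq1$.
\end{proposition}

\begin{proof}
\emph{Step 1: a translation.} By Lemma~\ref{lem:model}, choose a good fibration $X_1\to B$ with class $\eta$. We use the notation of Section~\ref{sec:lines}. Let $H^{\mathrm v}\supseteq\cR$ be the group of classes $\gamma$ with $\bar\gamma\in\QQ\eta$. It has rank one.

Since $K_\QQ\neq0$, there are sections $s,s'$ with Hodge classes, whose difference is a non-torsion element of $K$. Over $l^*$, the difference $s'-s$ is a section of the bundle of tori $G$. By the remark after Lemma~\ref{lem:smooth}, a positive multiple of it is homotopic to a section $\lambda$ that vanishes near $\partial l^*$. Translation by $\lambda$ is a diffeomorphism $\tau$ of $Y$, equal to the identity on each $Y_i$.

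The map $\tau$ acts trivially on the groups $H_2(F_i,\ZZ)$ and on the outer terms of \eqref{eq:Ystar}. Hence $(\tau-1)^3=0$ on $H_2(Y,\ZZ)$, and $(\tau-1)^2$ factors through the degree. So there is a class $\kappa\in\cR$ such that, for every section $s$ and every $k\in\ZZ$,
\begin{equation}\label{eq:tau}
[\tau^ks]-[s]\in H^{\mathrm v},\qquad[\tau^ks]+[\tau^{-k}s]=2[s]+k^2\kappa
\end{equation}
in $H_2(X_1,\ZZ)$. If $[s]$ is Hodge, the $\tau^ks$ are homotopic to holomorphic sections with pairwise distinct classes in $H_2(Y,\ZZ)$. Their volumes are therefore unbounded, and so $\bar\kappa$ is a positive multiple of $\eta$. Let $N_0$ be the order of $H^{\mathrm v}/\ZZ\cdot2\kappa$. We prove the proposition for $d\geq4N_0+33$.

\emph{Step 2: nearby fibrations.} By (F4), the fibration deforms over a small ball $S$ in the Hodge locus of $\eta$. For $u\in S$ and a general line near $l$, the manifolds $Y$, $Y_i$ and the section $\lambda$ deform along with it. So \eqref{eq:tau} holds on $X_u$, with the same $\kappa$.

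If $X_u$ has a Hodge class of degree one, then it has a Hodge class of positive square, and is projective \cite{Huy}. In this case, the fibration is good. Indeed, the critical locus in $Y$ still has codimension at least two, so the preimage of the discriminant is reduced. By Lemma~\ref{lem:fibers}(a), each of its components has leaves inside some $Y_i$. Their classes lie in $H^{\mathrm v}$. The component is thus proportional to $\eta$, and hence a union of fibers.

\emph{Step 3: choosing the deformation.} Fix an isotropic $\eta^*\in L_\QQ$ with $q(\eta,\eta^*)=1$, and let $P$ be the orthogonal complement of $\eta$ and $\eta^*$. Define the \emph{slope} of a vector $x$ of positive degree to be its projection to $P$, divided by $q(x,\eta)$. The transvections \eqref{eq:transvection} in $\Mon$ translate slopes by a lattice in $P$. Modulo these and $\QQ\eta$, there are only finitely many $v\in L^*$ of degree $d$. It suffices to treat one such equivalence class.

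A period orthogonal to $\eta$ has the form $\sigma_P+z\eta$, with $\sigma_P\in P_\CC$. A vector is Hodge if and only if its slope lies in the affine subspace $\{y\in P_\RR: q(\sigma_P,y)=-z\}$, which has dimension $b_2-4\geq1$. As $u$ runs through $S$, these subspaces fill an open set. One of them contains a line whose direction has rationally independent coordinates. By Kronecker's theorem, every lattice coset has points arbitrarily close to either end of this line, and the line through two such points is close to the original one.

Apply this to the slopes of vectors of degree one in $L^*$, and to the slopes in our equivalence class. We find $X=X_u$ carrying a Hodge class $\gamma$ of degree one and a Hodge vector $v_0$ from the equivalence class, with different slopes. We work on this $X$ from now on. We must treat $v=v_0+a\eta\in L^*$ for all large $a\in\QQ$, because $q(v)=q(v_0)+2ad$.

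\emph{Step 4: decomposing the class.} There is a Hodge class $\mu$ of degree zero with $\bar\mu=d\bar\gamma-v_0\notin\QQ\eta$. Choose Hodge classes $\gamma_1,\dots,\gamma_d$ of degree one with $\sum\bar\gamma_i=v_0$, such that the first $d-2$ alternate between $\gamma$ and $\gamma+\mu$. Adding opposite large multiples of $\mu$ to the last two, we can arrange that cyclically consecutive classes are distinct modulo $H^{\mathrm v}$.

Let $\bar\beta=mv$. Repeat the list $m$ times, and add to the last entry one of a fixed set of representatives for the finite group $H^{\mathrm v}/\cR$. By Theorem~\ref{thm:sections}, we obtain free sections $s_1,\dots,s_{md}$ with
\[
\beta\equiv\textstyle\sum_i[s_i]\mod\cR .
\]
They are drawn from a finite set that is independent of $\beta$, and we may assume $s_1=s_3=\dots=s_{31}$.

Put $e_j=\deg\Delta_j$. Assign to the $md-1$ consecutive pairs $(s_i,s_{i+1})$ a sequence of indices $j$, periodic of period $\deg\Delta\geq4$, in which $j$ occurs $e_j$ times per period. Then $j$ is used $u_j\leq e_j(md/4+1)$ times in all. The interval
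\begin{equation}\label{eq:interval}
u_j\leq a_j\leq md\,e_j-2u_j
\end{equation}
has length at least $d/4-3\geq N_0$. So we can choose integers $a_j$ in it such that
\[
\beta=\textstyle\sum_i[s_i]+\sum_ja_jR_j+2N\kappa
\]
for some $N\in\ZZ$. Here $2N\bar\kappa=m(a+O(1))\eta$, with a bound independent of $\beta$. So $N\to\infty$ as $a\to\infty$, uniformly in $m$.

Let $k=\lfloor\sqrt N/2\rfloor$, and write $N-4k^2=r_1^2+\dots+r_4^2$. Then $r_i=O(\sqrt k)$. The eight integers $k\pm r_i$ are therefore large, and their squares add up to $2N$. Replace the sixteen equal sections $s_1,s_3,\dots,s_{31}$ by the sections $\tau^{\pm(k\pm r_i)}s_1$. By \eqref{eq:tau}, these have Hodge classes, unchanged modulo $H^{\mathrm v}$. They are free once $a$ is large: in $\cQ_\QQ$, the classes of the $\tau^js_1$ form an arithmetic progression through a point with trivial stabilizer, so only finitely many $j$ fail. After this replacement,
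\[
\beta=\textstyle\sum_i[s_i]+\sum_ja_jR_j .
\]

\emph{Step 5: the tree.} Let $E_i$ be the divisor that Proposition~\ref{prop:free} associates with $s_i$. Then $E_i\neq E_{i+1}$, and a generic leaf of $E_i$ has exactly $e_j$ points mapping into $D_j$. Start with a generic leaf of $E_1$. Having reached a leaf of $E_i$, let $j$ be the index assigned to $(s_i,s_{i+1})$, and choose an unused point $x$ of the leaf that maps into $D_j$. One exists, because two consecutive indices can both equal $j$ only if $e_j\geq2$.

By Lemma~\ref{lem:attach}, a generic leaf of $D_j$ can be attached at $x$. It meets $E_{i+1}$, since $q(D_j,E_{i+1})>0$. If it does so at a point other than the attaching point, we use it to join our leaf to a leaf of $E_{i+1}$. Otherwise $x$ maps into $E_{i+1}$, and we attach a leaf of $E_{i+1}$ directly at $x$.

At the end, the chain contains at most $u_j$ leaves of $D_j$, and the sections still have $md\,e_j-2u_j$ unused points mapping into $D_j$. By \eqref{eq:interval}, we can attach leaves of $D_j$ until there are exactly $a_j$. This gives a tree of class $\beta$, and Proposition~\ref{prop:transport} applies.
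\end{proof}

To use this, we need isotropic vectors of controlled degree.

\begin{lemma}\label{lem:lattice}
For every $d_0\geq1$, there is $d_1$ such that every primitive $v\in L^*$ of positive square satisfies $d_0\leq q(v,\eta)\leq d_1$ for some primitive isotropic $\eta\in L$.
\end{lemma}

\begin{proof}
Choose isotropic vectors $\eta_i$ generating a sublattice of finite index $e$ in $L$, and a prime $p\geq d_0$ dividing neither $2e$ nor the discriminant of $L$. Consider the affine quadric
\[
q(x)=0,\qquad q(v,x)=pe .
\]
It is a translate of a nonzero level set of $q$ on $v^\perp$, which is indefinite of rank at least four. At a prime $p'\neq p$, some $q(v,\eta_i)$ divides $e$ in $\ZZ_{p'}$, so a multiple of $\eta_i$ is an integral solution. In $L/pL$, there is an isotropic vector that is orthogonal but not proportional to $v$. By Hensel's lemma, it lifts to a $p$-adic solution.

The Hasse principle and strong approximation hold for such quadrics \cite[Ch.~9, Thm.~1.5]{Cas}. So there is a solution $x\in L\setminus pL$. For the primitive vector $\eta$ on its ray, $q(v,\eta)$ is a multiple of $p$ dividing $pe$.
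\end{proof}

\subsection{Chains of curves in fibers}

\begin{lemma}\label{lem:points}
Let $f$ be a good fibration, and $D$ a uniruled prime divisor dominating $B$. Then at least $\deg R_D+2$ points of a generic leaf of $D$ map into $f^{-1}(\Delta)$.
\end{lemma}

\begin{proof}
A generic leaf avoids $f^{-1}(\operatorname{Sing}\Delta)$. Otherwise, by (F4), the variety $\Sigma$ of Lemma~\ref{lem:attach}(a) would be covered by isotropic subvarieties of dimension $n$, and $\sigma^{n-1}$ would vanish on it.

Choose a small general $(n-1)$-dimensional submanifold of $T_D$. The family of leaves over it is an $n$-fold $P$, and $g\colon P\to B$ is generically \'etale. The reduced preimage $S$ of $\Delta$ consists of $r$ disjoint sections, where $r$ is the number in question. Logarithmic forms pull back, giving a nonzero map $g^*\omega_B(\Delta)\to\omega_P(S)$. On a general leaf, this gives $(\deg\Delta-n-1)\deg R_D\leq r-2$. Finally, $\deg\Delta\geq2n\geq n+2$.
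\end{proof}

\begin{proposition}\label{prop:multiples}
Let $v\in L^*$ have positive square. Then $mv$ is ruling for all $m\gg0$.
\end{proposition}

\begin{proof}
Take $X$ as in Lemma~\ref{lem:model}, with $h$ a positive multiple of $v$. For distinct uniruled prime divisors, write $D\to D'$ if at least three points of a generic leaf of $D$ map into $D'$. A \emph{circuit} is a closed sequence of such arrows, and its class is the sum of the classes $R_D$ along it. Starting from a leaf with at most one node, we can attach a chain that follows a circuit for as long as we like.

Let $\eta_1=t'^i\eta$, with $i$ large. It is the class of a second good fibration, whose discriminant has as many components as $\Delta$, and $q(\eta,\eta_1)$ is large. The leaves of the divisors $D_j$ and $t'^iD_j$ thus have large degree with respect to the other fibration. By Lemma~\ref{lem:points}, each $D_j$ has an arrow to some $t'^iD_{j'}$, and conversely. So there is a circuit. Its class $c_*$ is a positive combination of $\eta$ and $\eta_1$.

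Automorphisms take circuits to circuits. As $k\to\infty$, the rays of
\[
c_1=t^kc_*,\quad c_2=t'^kc_*,\quad c_3=tc_2,\quad c_4=t^{-1}c_2
\]
tend to those of $\eta$, $\eta'$, $t\eta'$ and $t^{-1}\eta'$. These four vectors span $\NS(X)_\RR$. Moreover, $t\eta'+t^{-1}\eta'$ and $v$ are both positive combinations of $\eta$ and $\eta'$. We can therefore fix $k$ such that $v$ lies in the interior of the cone spanned by $c_1,\dots,c_4$. These classes generate a subgroup of some finite index $N$ in the group of Hodge classes. By Theorem~\ref{thm:sections}, the full group has generators $R_{E_1},\dots,R_{E_s}$.

Let $\mathcal E$ be the finite set consisting of the $E_i$ and the divisors in the four circuits. Apply a high power of $t'$ to the original circuit, to obtain a circuit of class $c_0$ none of whose divisors is proportional to a member of $\mathcal E$. We call it the \emph{trunk}. By Lemma~\ref{lem:model}(c), the leaves of its divisors meet every $E\in\mathcal E$.

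While building a chain along the trunk, we can attach a side leaf of any $E\in\mathcal E$ within two steps. The last leaf has two non-nodal points $x,x'$ mapping into the next divisor. If $x$ maps into $E$, attach the side leaf at $x$ and continue at $x'$. If not, continue at $x$. The new leaf then meets $E$ at a non-nodal point, where we attach the side leaf, and it still has a third point at which to continue.

Fix a number $M$ of turns around the trunk that leaves room for $sN+4$ side leaves. Four of these can be extended to chains along the four circuits. Hence every class
\begin{equation}\label{eq:classes}
Mc_0+\sum_{i=1}^sa_iR_{E_i}+\sum_{i=1}^4n_ic_i,\qquad0\leq a_i<N,\quad n_i\geq1,
\end{equation}
is the class of a tree. Every Hodge class has the form \eqref{eq:classes} if we allow arbitrary $n_i\in\ZZ$. In addition, some positive multiple $m_0v$ lifts to a class $\sum y_ic_i$ with positive integers $y_i$. The lifts of the vectors $mv$ fall into finitely many cosets modulo this class. So for $m\gg0$, all of them have the form \eqref{eq:classes}, and Proposition~\ref{prop:transport} applies.
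\end{proof}

\subsection{Proof of Theorems~\ref{thm:A} and~\ref{thm:B}}\label{sec:end}
There are finitely many $\Mon$-orbits of primitive isotropic vectors. Choose $d_0$ such that Proposition~\ref{prop:cusp} holds for all of them when $d\geq d_0$, and let $d_1$ be given by Lemma~\ref{lem:lattice}. Let $C_1>0$ bound the finitely many constants $C(\eta,d)$ with $d_0\leq d\leq d_1$. Then all positive multiples of a primitive vector $v\in L^*$ with $q(v)\geq C_1$ are ruling.

The primitive vectors with $0<q(v)<C_1$ form finitely many $\Mon$-orbits. By (M3), they correspond to finitely many components of the moduli space of polarized manifolds. This proves Theorem~\ref{thm:B}. By Proposition~\ref{prop:multiples}, only finitely many positive multiples of each of them can fail to be ruling. The vectors of positive square that are not ruling therefore have bounded square, which proves Theorem~\ref{thm:A}.\qed

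\end{document}
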